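\documentclass{amsart}
\usepackage{amssymb,amsmath,esint}
\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{problem}{Problem}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{step}{Step}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\gT}{\mathsf{T}}
\newcommand{\SU}{\mathsf{SU}}
\newcommand{\Gt}{\mathsf{G}_2}
\newcommand{\Spin}{\mathsf{Spin}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Vanishing circles]{Vanishing circles in collapsing manifolds with special holonomy}
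\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

What do the collapsed directions look like when manifolds with special holonomy collapse? In the two situations below one expects flat tori. We show that this is what one sees at generic points, with no assumption on the curvature tensor or on the topology.

\begin{mainthm}[Torus Fiber Theorem]\label{thm: tori}
Let $(M_i,p_i)$ be complete $n$-manifolds with $\Ric\ge-(n-1)$ which converge to a space $X$ of dimension $k<n$. Assume that either
\begin{enumerate}
\item[a)] the holonomy of $M_i$ is contained in $\SU(n/2)$, $\Gt$ or $\Spin(7)$, and $k\ge n-3$, or
\item[b)] the $M_i$ are K\"ahler and the collapse is Lagrangian.
\end{enumerate}
Then for any substantial sequence of subsets $S_i\subset M_i$ there are, along a subsequence, points $q_i\in S_i$ with a tower over $\R^k$ all of whose levels are flat tori.
\end{mainthm}

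The dimension of a limit space is that of its tangent cones at almost every point \cite{CN}. Measurable sets $S_i$ are \emph{substantial} if, for some $R$, they lie in $B_R(p_i)$ and $\vol(S_i)/\vol(B_R(p_i))$ is bounded away from $0$. A \emph{tower} over $\R^k$ at the points $q_i$ consists of scales $r_i^1,\dots,r_i^s$ with $r_i^1\to0$ and $r_i^{j+1}/r_i^j\to0$, and of compact spaces $K_1,\dots,K_s$ of positive dimension, the \emph{levels}, such that
\[
\bigl(\tfrac1{r_i^j}M_i,q_i\bigr)\longrightarrow \R^{k_j}\times K_j,\qquad
k_1=k,\quad k_{j+1}=k_j+\dim K_j,\quad k_{s+1}=n .
\]
Thus the levels account for all $n-k$ collapsed directions. A collapse of K\"ahler manifolds $(M_i,\omega_i)$ is \emph{Lagrangian} if $k=n/2$ and Poisson brackets tend weakly to zero, that is,
\begin{equation}\label{eq: lagr}
\frac1{\vol(B_1(p_i))}\int \chi_i\,\omega_i(\nabla f_i,\nabla g_i)\longrightarrow0
\end{equation}
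for all uniformly Lipschitz $\chi_i,f_i,g_i$, with $\chi_i$ uniformly bounded and supported in some $B_R(p_i)$. This is a weak way of saying that the collapsed directions are Lagrangian, and it does not presuppose a fibration. Part b) can be viewed as a metric Liouville--Arnold theorem.

Collapse of Calabi--Yau manifolds along Lagrangian tori was predicted by Strominger, Yau and Zaslow \cite{SYZ}, Kontsevich and Soibelman \cite{KS}, and Gross and Wilson \cite{GW}. Torus fibers have been found in algebraic situations, see \cite{GW} and Li \cite{Li}. In dimension four Cheeger and Tian \cite{CT2} obtained nilpotent collapse from an $L^2$ bound on the curvature, and Sun and Zhang \cite{SZ} described the hyperk\"ahler case under such a bound. In general dimensions, nilpotent fibers are known when the local fundamental group is assumed to have maximal rank (Naber and Zhang \cite{NZ}), or when local covers are assumed to be almost Euclidean (see Wang \cite{W2}). Those results produce fibrations, and Theorem~\ref{thm: tori} does not. On the other hand, it applies to arbitrary sequences, and the existence of short essential loops is part of its conclusion.

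The theorem is the extremal case of a general count. Let $\cF$ be a finite set of alternating forms on $\R^n$. An \emph{$\cF$-structure} on a Riemannian manifold is a set of parallel forms which at each point is given by $\cF$ in some orthonormal basis. For a subspace $E\subset\R^n$ let $E^+$ be the span of $E$ and of the vectors dual to
\[
\varphi(e_1,\dots,e_{p-1},\,\cdot\,),\qquad \varphi\in\cF\text{ of degree }p,\quad e_1,\dots,e_{p-1}\in E .
\]
Let $c(k)$ be the minimum of $\dim E^+-k$ over all $k$-dimensional $E$.

\begin{mainthm}[Vanishing Circle Theorem]\label{thm: circles}
Let $(M_i,p_i)$ be complete $n$-manifolds with $\Ric\ge-(n-1)$ and an $\cF$-structure, converging to a space of dimension $k$. For any substantial sequence $S_i$ there are, along a subsequence, points $q_i\in S_i$ with a tower over $\R^k$ whose levels satisfy
\[
b_1(K_1)+\dots+b_1(K_s)\ge c(k).
\]
\end{mainthm}

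One has to look at all levels. The end of a Tian--Yau metric \cite{TY} on the complement of a K3 surface collapses to a ray. Here $K_1$ is the K3 surface and $K_2$ is a circle, which has finite order in homology on the scale of $K_1$.

For noncollapsed K\"ahler limits Cheeger, Colding and Tian \cite{CCT} proved that the Euclidean factor of a tangent cone is complex, and Cheeger and Tian \cite{CT1} treated the other holonomy groups. The next corollary is a counterpart for collapsed limits.

\begin{maincor}\label{cor: llc}
Let $(M_i,p_i)$ be complete $n$-manifolds with $\Ric\ge-(n-1)$ converging to a space of dimension $k$. Assume there are $L,r_0>0$ such that every loop in a ball $B_r(q)\subset M_i$ with $r\le r_0$ is contractible in $B_{Lr}(q)$. Then
\begin{enumerate}
\item[$\bullet$] $k$ is even if the $M_i$ are K\"ahler,
\item[$\bullet$] $k$ is divisible by $4$ if they are hyperk\"ahler,
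\item[$\bullet$] $k\in\{0,1,3,7\}$ if their holonomy is contained in $\Gt$, and
\item[$\bullet$] $k\in\{0,1,2,4,8\}$ if their holonomy is contained in $\Spin(7)$.
\end{enumerate}
\end{maincor}

\begin{maincor}\label{cor: bounded}
Suppose that the manifolds in Theorem~\ref{thm: tori} are Ricci flat, and let $R,\eps>0$. Then the set of all $q\in B_R(p_i)$ with $\inj(q)<\eps$ and
\[
|\Rm|\le \eps\inj(q)^{-2}\quad\text{on }B_{\inj(q)/\eps}(q)
\]
fills a portion of $B_R(p_i)$ which tends to $1$.
\end{maincor}

In case a) this corollary could also be deduced from the existence of towers and the codimension four theorem of Cheeger and Naber \cite{ChN}. That theorem applies to the last level, which is noncollapsed. The difficulty in Theorems~\ref{thm: tori} and~\ref{thm: circles} lies in the other levels, which are collapsed limits and could be very singular.

The parallel forms turn the harmonic coordinates of Cheeger and Colding into vector fields which are almost parallel in $L^2$ and point in collapsed directions. We follow these fields down the scales by means of the Rescaling Theorem of Kapovitch and Wilking \cite{KW} and their reverse induction on the dimension of the limit. On each level the fields converge to Killing fields, which may be shorter than the original ones. If a field loses length, what is lost reappears on a later level. The main point is that a field which keeps its length forces a circle. To prove this we stretch the level in the direction of the Killing fields and show that it keeps nonnegative Ricci curvature in the synthetic sense, although no such statement is available for the approximating manifolds.

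\section*{Organization of the Paper}
\begin{enumerate}
\item[1.] Prerequisites
\item[2.] Parallel forms and vertical frames
\item[3.] Two examples behind the proof
\item[4.] Limits of vertical frames
\item[5.] The stretched Bochner inequality
\item[6.] The Stretching Theorem
\item[7.] The Induction Theorem for vertical frames
\item[8.] Circles and tori
\end{enumerate}

Section~\ref{sec: pre} collects the results we quote. Section~\ref{sec: forms} contains everything that involves the parallel forms, and section~\ref{sec: idea} is only motivation. Sections~\ref{sec: limits} to~\ref{sec: stretch} deal with a single level. The levels are put together in section~\ref{sec: induction}, and the results stated above are deduced in section~\ref{sec: main}.

\section{Prerequisites}\label{sec: pre}

\subsection{Ricci curvature}
We use the Bishop--Gromov inequality, the weak type 1-1 inequality for the maximal function, the Poincar\'e inequality and the segment inequality of \cite{CC}.

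\begin{thm}[\cite{CC,CC2}]\label{thm: cc}
Suppose $\Ric_{M_i}\ge-\eps_i\to0$ and $(M_i,p_i)\to(\R^k,0)$. Then there are $R_i\to\infty$ and uniformly Lipschitz harmonic maps $b=(b^1,\dots,b^k)\colon B_{R_i}(p_i)\to\R^k$ which converge to the identity of $\R^k$ and satisfy, for every $R$,
\begin{equation}\label{eq: cc}
\fint_{B_R(p_i)}\sum_\alpha|\Hess b^\alpha|^2+\sum_{\alpha,\beta}\bigl|\langle\nabla b^\alpha,\nabla b^\beta\rangle-\delta_{\alpha\beta}\bigr|\longrightarrow0 .
\end{equation}
\end{thm}

\begin{thm}[{\cite[Theorem 5.1 and Lemma 2.1]{KW}}]\label{thm: kw}
Assume in addition $k<n$. Along a subsequence there are $\lambda_i\to\infty$ and sets $G_i\subset B_1(p_i)$ with $\vol(G_i)/\vol(B_1(p_i))\to1$ such that, for any $x_i\in G_i$, every limit of $(\lambda_iM_i,x_i)$ is a product $\R^k\times K$ with $K$ compact and not a point. If the maps $\lambda_i(b-b(x_i))$ satisfy \eqref{eq: cc} on $(\lambda_iM_i,x_i)$, then they subconverge to the projection onto the Euclidean factor of such a splitting.
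\end{thm}

For $k=0$ this just means rescaling to a fixed diameter.

\subsection{Synthetic Ricci bounds}
The class of $\mathrm{RCD}(0,n)$ spaces is uniformly doubling and closed under measured Gromov--Hausdorff convergence. It contains the limits of $n$-manifolds with $\Ric\ge-\eps_i\to0$. If such a space is a metric product $\R^k\times K$, then the measure splits as well and $K$ is $\mathrm{RCD}(0,n)$ \cite{G1}. For vector fields on these spaces we refer to \cite{G2}.

\begin{thm}\label{thm: rcd}
Let $(K,d,m)$ be a compact $\mathrm{RCD}(0,n)$ space.
\begin{enumerate}
\item[a)] \cite{MN,KM,GP,BS} There is an integer $l=\dim K$ such that $m$ is concentrated on a countably $l$-rectifiable set and vanishes on sets of $l$-dimensional Hausdorff measure zero. The tangent module has dimension $l$.
\item[b)] \cite{GS,So} The isometry group of $K$ is a Lie group.
\item[c)] \cite{MW,W1} The space $K$ has a simply connected universal cover, which splits as $\R^\beta\times N$ with $N$ compact and $\mathrm{RCD}(0,n)$. The deck group acts on $\R^\beta$ with finite kernel as a crystallographic group.
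\end{enumerate}
\end{thm}

By c), $b_1(K)$ is the dimension of the space of vectors in $\R^\beta$ fixed by the linear parts of the deck transformations. In particular,
\begin{equation}\label{eq: b1}
b_1(K)\le\dim K,\quad\text{with equality only if $K$ is a flat torus.}
\end{equation}

Let $\cA(K)$ be the linear span of the eigenfunctions of the Laplacian. Its elements are Lipschitz, and it is dense in $C(K)$, in $W^{1,2}(K)$ and in the domain $D(\Delta)$. A Sobolev function with $|\nabla f|\le1$ has a $1$-Lipschitz representative. We call a function \emph{good} if it is bounded and Lipschitz and has bounded Laplacian. There are good cutoff functions \cite{MN}, and hence good partitions of unity.

\begin{thm}[\cite{AGS,EKS}]\label{thm: BL}
Let $N$ be a compact metrizable space with a finite measure $m$ of full support. Let $\cE$ be a strongly local Dirichlet form on $L^2(m)$ with carr\'e du champ $\Gamma$, generator $L$ and semigroup $P_t$. Assume that functions with $\Gamma(f)\le1$ have continuous representatives, and that
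\[
d_\cE(x,y)=\sup\{f(x)-f(y)\mid \Gamma(f)\le1\}
\]
is a metric inducing the topology. If
\[
\Gamma(P_tf)+\tfrac{2t}{n}(LP_tf)^2\le P_t\Gamma(f)
\]
for all $f\in D(\cE)$ and $t>0$, then $(N,d_\cE,m)$ is $\mathrm{RCD}(0,n)$, and $|\nabla f|^2=\Gamma(f)$ on this space.
\end{thm}

\subsection{Convergence of functions}
We always use the measures $m_i=\vol/\vol(B_1(p_i))$ and assume that they converge to a measure $m$ on the limit $Y$. Weak and strong $L^2$-convergence along such a sequence are understood as in \cite{GMS,AH}, where the following facts can be found.

\begin{lem}\label{lem: conv}
Let $Y_i\to Y$ be a convergent sequence of manifolds, or of $\mathrm{RCD}$ spaces, with a common lower Ricci bound and a common upper dimension bound.
\begin{enumerate}
\item[a)] Every Lipschitz function $f$ on $Y$ is the locally uniform limit of uniformly Lipschitz functions $f_i$ with $|\nabla f_i|\to|\nabla f|$ strongly in $L^2_{\rm loc}$.
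\item[b)] A sequence $f_i$ which is bounded in $W^{1,2}_{\rm loc}$ subconverges strongly in $L^2_{\rm loc}$. Its limit satisfies $\int\chi|\nabla f|^2\le\liminf\int\chi|\nabla f_i|^2$ for continuous compactly supported $\chi\ge0$.
\item[c)] Let $f=e^{s\Delta}h$ with $s>0$ and $h\in L^2\cap L^\infty(Y)$. Choose uniformly bounded $h_i\to h$ strongly in $L^2$, nonnegative if $h$ is, and put $f_i=e^{s\Delta}h_i$. Then the $f_i$ are uniformly Lipschitz and converge locally uniformly to $f$. Moreover $f_i\to f$ and $\Delta f_i\to\Delta f$ strongly in $W^{1,2}$.
\end{enumerate}
\end{lem}

We call the functions in c) \emph{heat approximations} of $f$. By Bochner's formula their Hessians are bounded in $L^2$.

\subsection{Notations and conventions}
\begin{enumerate}
\item[$\bullet$] Manifolds are complete and connected. We pass to subsequences without further notice, and we drop the index $i$ from the maps $b$ and from vector fields on $M_i$.
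\item[$\bullet$] We write $Zf$ for $\langle Z,\nabla f\rangle$. When a metric is rescaled, vector fields are rescaled so as to keep their length.
\item[$\bullet$] For sets $S_i\subset M_i$ let $\sigma\in L^\infty(Y)$ be the weak limit of their characteristic functions. If the $S_i$ are substantial, then $\sigma\ne0$.
\item[$\bullet$] Let $y\in Y$ be a Lebesgue point of $\sigma$ with $\sigma(y)>0$, at which all tangent cones are $\R^{\dim Y}$, and let $y_i\to y$. If $\mu_i\to\infty$ slowly enough, then $(\mu_iM_i,y_i)\to(\R^{\dim Y},0)$ and $S_i$ fills a definite portion of the unit ball. We call this a \emph{slow blow-up} at $y$. Suppose that numbers $a_i(\mu)$ satisfy $\limsup_{\mu\to\infty}\limsup_{i\to\infty}a_i(\mu)\le a$. Then we can also arrange $\limsup a_i(\mu_i)\le a$, for countably many such conditions at once.
\end{enumerate}

\section{Parallel forms and vertical frames}\label{sec: forms}

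\begin{defin}\label{def: frame}
Let $\Ric_{M_i}\ge-\eps_i\to0$ and $R_i\to\infty$, and let $b\colon B_{R_i}(p_i)\to\R^k$ be uniformly Lipschitz harmonic maps satisfying \eqref{eq: cc}. A \emph{vertical frame of rank $c$} consists of smooth, uniformly bounded, divergence free vector fields $Z_1,\dots,Z_c$ on $B_{R_i}(p_i)$ such that, for every $R$,
\begin{equation}\label{eq: frame}
\fint_{B_R(p_i)}\sum_j|\nabla Z_j|^2+\sum_{j,l}\bigl|\langle Z_j,Z_l\rangle-\delta_{jl}\bigr|+\sum_{j,\alpha}|Z_jb^\alpha|\longrightarrow0 .
\end{equation}
\end{defin}

\begin{lem}\label{lem: frame}
In the situation of Theorem~\ref{thm: cc} assume that the $M_i$ have $\cF$-structures. Then there are a $k$-dimensional $E\subset\R^n$ and a vertical frame of rank $\dim E^+-k$. The space $E$ has an orthonormal basis $e_\alpha$ with $\omega_i(\nabla b^\alpha,\nabla b^\beta)\to\omega(e_\alpha,e_\beta)$ in $L^2_{\rm loc}$ for every $2$-form $\omega\in\cF$.
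\end{lem}

\begin{proof}
Consider the finite family consisting of the fields $\nabla b^\alpha$ and of the fields $W$ dual to
\[
\varphi_i(\nabla b^{\alpha_1},\dots,\nabla b^{\alpha_{p-1}},\,\cdot\,),
\]
where $\varphi_i$ runs through the parallel forms. They are uniformly bounded, and $|\nabla W|\le C|\Hess b|$. They are divergence free, because $b$ is harmonic, $\varphi_i$ is parallel and alternating, and $\Hess b^\alpha$ is symmetric.

By \eqref{eq: cc} and the Poincar\'e inequality, the Gram matrix of the family converges in $L^2_{\rm loc}$ to a constant matrix. Choose points $x_i\in B_1(p_i)$ at which it converges to this matrix, and identify $T_{x_i}M_i$ with $\R^n$ so that the parallel forms become $\cF$. Then $\nabla b^\alpha(x_i)\to e_\alpha$ for orthonormal vectors $e_\alpha$. Let $E$ be their span. The limits of all members of the family span $E^+$, and the constant matrix is their Gram matrix.

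Write an orthonormal basis of $E^+\cap E^\perp$ as linear combinations of these limits. The same linear combinations of the fields form a vertical frame. The last assertion concerns entries of the Gram matrix.
\end{proof}

We take $\cF=\{\omega\}$ in the K\"ahler case, the three K\"ahler forms in the hyperk\"ahler case, $\{\omega,\operatorname{Re}\Omega,\operatorname{Im}\Omega\}$ for $\SU(n/2)$, $\{\varphi,*\varphi\}$ for $\Gt$, and the Cayley form for $\Spin(7)$.

\begin{lem}\label{lem: algebra}
\begin{enumerate}
\item[a)] For $\SU(n/2)$, $\Gt$ and $\Spin(7)$ we have $c(k)=n-k$ if $k\ge n-3$.
\item[b)] We have $c(k)>0$ for all values of $k$ excluded in Corollary~\ref{cor: llc}.
\end{enumerate}
\end{lem}

\begin{proof}
In the K\"ahler and hyperk\"ahler cases $E^+$ is the complex, respectively quaternionic, span of $E$.

For $\SU(n/2)$ and $k\ge n-3$, the space $E+JE$ has complex codimension at most one. If it is a hyperplane, choose a complex basis $e_1,\dots,e_{n/2-1}$ of it inside $E$. The real and imaginary parts of $\Omega(e_1,\dots,e_{n/2-1},\cdot)$ are dual to a basis of the orthogonal line.

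For the exceptional groups we use the cross products of \cite{HL}. In the case of $\Gt$, two orthonormal vectors $e_1,e_2\in E$ lie in a unique associative $3$-plane $A$, and $A\subset E^+$. Thus $c(2)=1$. If $k\ge4$, there is $e_3\in E$ whose component $u$ in $A^\perp$ is not zero. Modulo $A$ and up to sign, the vectors dual to $\varphi(e_1,e_3,\cdot)$, $\varphi(e_2,e_3,\cdot)$ and $*\varphi(e_1,e_2,e_3,\cdot)$ are $e_1\times u$, $e_2\times u$ and $(e_1\times e_2)\times u$. Together with $u$ they span $A^\perp$.

In the case of $\Spin(7)$, three orthonormal vectors $e_1,e_2,e_3\in E$ lie in a unique Cayley $4$-plane $C$, and $C\subset E^+$. Thus $c(3)=1$. If $k\ge5$, there is $e_4\in E$ with a nonzero component $u\in C^\perp$. Modulo $C$ we have $e_\alpha\times e_\beta\times e_4=e_\alpha\times e_\beta\times u$ for $\alpha<\beta\le3$. These three vectors and $u$ span $C^\perp$.
\end{proof}

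\begin{lem}\label{lem: lagr}
A sufficiently slow blow-up of a Lagrangian collapse has a vertical frame of rank $n/2$.
\end{lem}

\begin{proof}
Put $I(\chi,f,g)=\int\chi\,\omega_i(\nabla f,\nabla g)\,dm_i$. Since $J\nabla f$ is divergence free, $I$ is alternating in its three Lipschitz arguments as long as one of them has compact support. So $I$ changes by $o(1)$ if, among uniformly Lipschitz functions, we change $f$ or $g$ by a function tending to $0$ locally uniformly.

Let $\chi=\max\{0,1-\mu\, d(y_i,\cdot)\}$. For fixed $\mu$, condition \eqref{eq: lagr} says that the supremum of $|I(\chi,f,g)|/\int\chi$ over all $1$-Lipschitz $f,g$ tends to $0$. This quantity is scale invariant, and we may assume that it still tends to $0$ for $\mu=\mu_i$. In $\mu_iM_i$ we take for $f,g$ two $1$-Lipschitz approximations of coordinate functions, and then replace them by $b^\alpha,b^\beta$. This gives $\omega(e_\alpha,e_\beta)=0$ in Lemma~\ref{lem: frame}. Hence $E^+=E\oplus JE=\R^n$.
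\end{proof}

\section{Two examples behind the proof}\label{sec: idea}

Divide $\mathbb{C}\times\R$ by the screw motion which rotates by $\delta$ and translates by $\delta$. As $\delta\to0$ these flat manifolds converge to a surface of revolution diffeomorphic to the plane. The parallel unit field along the axis converges to the rotation field, which has length $r/\sqrt{1+r^2}<1$. The limit contains no essential circle. The missing length points along the collapsed fiber, and that is where the circle is found.

The Hopf field on the round $S^3$ has length $1$. If it were the limit of a vertical frame, nothing would be left for the next level and no circle would have been found. To see why this should not happen, stretch the metric along the field. For a parallel field the curvature does not change, whereas the Hopf field produces Berger spheres with negative Ricci curvature.

Our fields are only almost parallel in $L^2$, so stretching $M_i$ destroys the curvature bound. We therefore stretch the limit, and check the Bochner inequality for the stretched energy directly.

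\section{Limits of vertical frames}\label{sec: limits}

In sections~\ref{sec: limits} to~\ref{sec: stretch} we fix the following situation. We have $\Ric_{M_i}\ge-\eps_i\to0$ and
\[
(M_i,p_i)\to Y=\R^k\times K
\]
with $K$ compact. The maps $b$ converge to the projection onto $\R^k$, and $Z_1,\dots,Z_c$ is a vertical frame.

Let $Z=\sum t_jZ_j$ with $t\in\R^c$. Let $f_i\to f$ and $\chi_i\to\chi$ be uniformly Lipschitz, with the $\chi_i$ supported in a fixed ball. Since $\int\chi_i\,Zf_i=-\int f_i\,Z\chi_i$, this integral depends on $f_i$ and $\chi_i$ equicontinuously for the uniform norm. Along a subsequence, $Zf_i$ therefore converges weakly for all such data, and the limit $zf$ depends only on $f$.

By Lemma~\ref{lem: conv} a), $|zf|\le|t|\,|\nabla f|$. Thus $z=\sum t_jz_j$ is a vector field on $Y$ with $|z|\le|t|$. We put
\[
v(y)=\bigl(\delta_{jl}-\langle z_j,z_l\rangle(y)\bigr)_{j,l}.
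\]
This positive semidefinite matrix measures the length lost in the limit. Its semidefiniteness is equivalent to
\begin{equation}\label{eq: contraction}
\sum_j(z_jf)^2\le|\nabla f|^2\quad\text{for all }f.
\end{equation}

The next lemma is a variant of the convergence of gradient flows to isometries in \cite[Section 3]{KW}.

\begin{lem}\label{lem: flow}
Each $z=z_j$ generates a one-parameter group $\Phi_t$ of measure preserving isometries of $Y$, in the sense that $f\circ\Phi_t-f=\int_0^t(zf)\circ\Phi_s\,ds$ for Lipschitz $f$. Moreover $\Phi_t=\mathrm{id}\times\Psi_t$ for isometries $\Psi_t$ of $K$.
\end{lem}

\begin{proof}
The flow $\phi_t$ of $Z=Z_j$ is measure preserving and has bounded speed. By the first variation formula, $|\frac d{dt}d(\phi_tx,\phi_ty)|$ is at most the integral of $|\nabla Z|$ over a minimal geodesic from $\phi_tx$ to $\phi_ty$. The segment inequality and \eqref{eq: frame} give, for all $R$ and $T$,
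\[
\int_{B_R(p_i)\times B_R(p_i)}\sup_{|t|\le T}\bigl|d(\phi_tx,\phi_ty)-d(x,y)\bigr|\longrightarrow0 .
\]

Push $m_i$ forward to the space of Lipschitz curves by sending a point to its flow line. These measures subconverge to a measure $\nu$ on curves $\R\to Y$. It is invariant under time shifts, and each evaluation map $e_t$ takes it to $m$. Any two curves in the support of $\nu$ have constant distance. Since $m$ has full support, $e_t$ is a homeomorphism from the support of $\nu$ onto $Y$. Hence $\Phi_t=e_t\circ e_0^{-1}$ is a one-parameter group of measure preserving isometries, and $\phi_t\to\Phi_t$ in measure.

The formula for the generator follows by passing to the limit in
\[
\int\chi_i\,(f_i\circ\phi_t-f_i)=\int_0^t\!\!\int(\chi_i\circ\phi_{-s})\,Zf_i\,dm_i\,ds .
\]
By \eqref{eq: frame}, $z$ annihilates the Euclidean coordinates. As $K$ is compact, every isometry of $Y$ is a product, and the last claim follows.
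\end{proof}

So $z_j$ is a vector field on $K$, and it acts on each eigenspace of the Laplacian of $K$ as a skew symmetric endomorphism.

For $R>2$ let $\theta_R(x)=\exp(-|x|^2/R^2)$ on $\R^k$. If $\psi\in\cA(K)$, then $f=\theta_R\psi$ has heat approximations $f_i$. The same holds for $z_jf=\theta_R\,z_j\psi$. Since $Z_jf_i$ is bounded in $W^{1,2}_{\rm loc}$, Lemma~\ref{lem: conv} b) yields
\begin{equation}\label{eq: strong}
Z_jf_i\to z_jf\quad\text{strongly in }L^2_{\rm loc}.
\end{equation}

\begin{lem}\label{lem: commute}
The flows of $z_1,\dots,z_c$ commute.
\end{lem}

\begin{proof}
Let $\psi,\psi'$ lie in the same eigenspace. Put $f=\theta_R\psi$ and $g=\theta\psi'$, where $\theta\ge0$ is a bump function on $\R^k$, and let $g_i\to g$ be uniformly Lipschitz with bounded supports. Then
\[
\int(Z_jf_i)(Z_lg_i)-(Z_lf_i)(Z_jg_i)=\int g_i\,[Z_j,Z_l]f_i\longrightarrow0 .
\]
By \eqref{eq: strong} we obtain $\int_K(z_j\psi)(z_l\psi')-(z_l\psi)(z_j\psi')=0$. So $z_j$ and $z_l$ commute on every eigenspace. Since eigenfunctions separate points, the flows commute.
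\end{proof}

\section{The stretched Bochner inequality}\label{sec: bochner}

For $0\le a<1$ put
\begin{align*}
B(f;\chi)&=\int\tfrac12\Delta\chi\,|\nabla f|^2+\chi(\Delta f)^2+\Delta f\,\langle\nabla f,\nabla\chi\rangle,\\
Q_a(f)&=\tfrac1n\Bigl(\Delta f-a\sum_jz_j^2f\Bigr)^2+2a\sum_j|\nabla z_jf|^2-a^2\sum_{j,l}(z_lz_jf)^2 .
\end{align*}
The first expression is the weak form of $\int\chi\,(\tfrac12\Delta|\nabla f|^2-\langle\nabla f,\nabla\Delta f\rangle)$. The second is nonnegative by \eqref{eq: contraction}.

\begin{prop}\label{prop: bochner}
For all $f\in D(\Delta)$ and all good $\chi\ge0$ on $K$,
\begin{equation}\label{eq: bochner}
B(f;\chi)\ge\int\chi\,Q_a(f).
\end{equation}
\end{prop}

\begin{proof}
We first work on $Y$, with $f=\theta_R\psi$ for $\psi\in\cA(K)$ and with $\chi=\theta_3\,e^{s\Delta}\chi'$ for a good $\chi'\ge0$ on $K$ and $0<s\le1$. Let $f_i$ and $\chi_i\ge0$ be heat approximations, and put $H=\Hess f_i$. Bochner's formula and Lemma~\ref{lem: conv} c) give
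\[
B(f;\chi)=\lim B(f_i;\chi_i)\ge\limsup\int w_i|H|^2,
\]
where $w_i$ is $\chi_i$ multiplied by a fixed Lipschitz cutoff function of $d(p_i,\cdot)$ with values in $[0,1]$. Let $w$ be the limit of the $w_i$.

Let $A=\mathrm{id}-a\sum Z_j\otimes Z_j$, and let $\Omega_i$ be the set where $A\ge0$. Since $a<1$, \eqref{eq: frame} shows that the complement of $\Omega_i$ in any fixed ball has measure tending to $0$. On $\Omega_i$ we have
\[
\tfrac1n(\tr AH)^2\le\tr(AHAH)=|H|^2-\sum_jq(HZ_j),
\]
where the quadratic form
\[
q(\xi)=2a|\xi|^2-a^2\sum_l\langle\xi,Z_l\rangle^2
\]
is nonnegative on $\Omega_i$. We pass to the limit in each term.

Fix $j$. Let $u=z_jf$ and $u_i=Z_jf_i$, and let $u_i^*$ be heat approximations of $u$. By \eqref{eq: strong} and \eqref{eq: frame}, both $u_i-u_i^*$ and $HZ_j-\nabla u_i$ tend to $0$ in $L^2_{\rm loc}$. Integration by parts gives
\begin{align*}
\int w_i\langle\nabla(u_i-u_i^*),\nabla u_i^*\rangle&=-\int(u_i-u_i^*)\operatorname{div}(w_i\nabla u_i^*)\longrightarrow0,\\
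\int w_i\,Z_l(u_i-u_i^*)\,Z_lu_i^*&=-\int(u_i-u_i^*)\,Z_l(w_i\,Z_lu_i^*)\longrightarrow0,
\end{align*}
because $\Hess u_i^*$ is bounded in $L^2$. On $\Omega_i$ we have
\[
q(HZ_j)\ge2q(HZ_j,\nabla u_i^*)-q(\nabla u_i^*).
\]
The right hand side is bounded in $L^2_{\rm loc}$, so its integral against $w_i$ over the complement of $\Omega_i$ tends to $0$. Applying \eqref{eq: strong} to $u$, we conclude
\[
\liminf\int_{\Omega_i}w_i\,q(HZ_j)\ge\lim\int w_i\,q(\nabla u_i^*)=\int w\Bigl(2a|\nabla u|^2-a^2\sum_l(z_lu)^2\Bigr).
\]

Next, $Z_j(u_i-u_i^*)$ is bounded in $L^2_{\rm loc}$ and tends weakly to $0$, again by integration by parts. So $H(Z_j,Z_j)$ converges weakly to $z_j^2f$, and $\tr AH$ converges weakly to $\Delta f-a\sum z_j^2f$. Multiplication by the characteristic function of $\Omega_i$ does not change the weak limit. Lower semicontinuity of the $L^2$ norm now gives $B(f;\chi)\ge\int w\,Q_a(f)$. Removing the cutoff proves \eqref{eq: bochner} on $Y$ for these $f$ and $\chi$.

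Let $R\to\infty$ and integrate over $\R^k$, using $\int\Delta\theta_3=0$. Then let $s\to0$. This gives \eqref{eq: bochner} on $K$ for $\psi$ and $\chi'$.

Finally, $z_j$ preserves eigenspaces and satisfies \eqref{eq: contraction}. Hence the $L^2$ norms of $\nabla z_j\psi$ and $z_lz_j\psi$ are at most $\|\Delta\psi\|_{L^2}$. Both sides of \eqref{eq: bochner} are therefore continuous in the graph norm of $\Delta$, for which $\cA(K)$ is dense.
\end{proof}

\section{The Stretching Theorem}\label{sec: stretch}

\begin{thm}[Stretching Theorem]\label{thm: stretch}
Let $(N,d,m)$ be a compact simply connected $\mathrm{RCD}(0,n)$ space. Let $z_1,\dots,z_c$ be vector fields generating commuting one-parameter groups of measure preserving isometries. Assume \eqref{eq: contraction}, and assume \eqref{eq: bochner} for all $0\le a<1$ and all $f,\chi\in\cA(N)$ with $\chi\ge0$. Then at almost every point
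\[
\Bigl|\sum t_jz_j\Bigr|<|t|\quad\text{for all }t\in\R^c\setminus\{0\}.
\]
\end{thm}

\begin{proof}
We may assume that $N$ is not a point. Let $\gT$ be the closure of the group generated by the flows. It is compact and abelian. For $0\le a\le1$ put
\[
\Gamma_a(f)=|\nabla f|^2-a\sum_j(z_jf)^2,\qquad\Delta_a=\Delta-a\sum_jz_j^2 .
\]
A linear map and its adjoint have the same norm. So we have to show that $\Gamma_1$, viewed as a quadratic form on the tangent module, is positive definite almost everywhere.

For $a<1$ we have $(1-a)|\nabla f|^2\le\Gamma_a(f)\le|\nabla f|^2$. Thus $\int\Gamma_a$ is a strongly local Dirichlet form with domain $W^{1,2}(N)$. Its distance $d_a$ is $\gT$-invariant, is nondecreasing in $a$, and satisfies
\[
d\le d_a\le(1-a)^{-1/2}d .
\]

\begin{step}
For $a<1$ the space $N_a=(N,d_a,m)$ is $\mathrm{RCD}(0,n)$.
\end{step}

The $z_j$ are commuting skew symmetric operators on each eigenspace of $\Delta$. So the generator of $\int\Gamma_a$ is given by $\Delta_a$ on $\cA(N)$, and its semigroup $P_t$ preserves $\cA(N)$. For $f\in\cA(N)$ we have, in the weak sense,
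\begin{align*}
\tfrac12\Delta(z_jf)^2-(z_jf)(z_j\Delta f)&=|\nabla z_jf|^2,\\
\tfrac12z_j^2|\nabla f|^2-\langle\nabla f,\nabla z_j^2f\rangle&=|\nabla z_jf|^2,\\
\tfrac12z_l^2(z_jf)^2-(z_jf)(z_jz_l^2f)&=(z_lz_jf)^2 .
\end{align*}
The first and third identities hold because the operators commute. For the second, differentiate $|\nabla f|^2\circ\Psi_t=|\nabla(f\circ\Psi_t)|^2$ twice, where $\Psi_t$ is the flow of $z_j$.

For nonnegative $\chi\in\cA(N)$ these identities and \eqref{eq: bochner} give
\begin{align*}
\int\tfrac12\Delta_a\chi\,\Gamma_a(f)&-\chi\,\Gamma_a(f,\Delta_af)\\
&=B(f;\chi)-\int\chi\Bigl(2a\sum_j|\nabla z_jf|^2-a^2\sum_{j,l}(z_lz_jf)^2\Bigr)\\
&\ge\tfrac1n\int\chi(\Delta_af)^2 .
\end{align*}
Together with Jensen's inequality this yields
\[
\frac d{ds}\int P_s\chi\;\Gamma_a(P_{t-s}f)\ge\tfrac2n\int P_s\chi\,(\Delta_aP_{t-s}f)^2\ge\tfrac2n\int\chi\,(\Delta_aP_tf)^2 .
\]
Integrate over $s\in[0,t]$. By the density of $\cA(N)$ in $C(N)$ and in $W^{1,2}(N)$, we obtain the hypothesis of Theorem~\ref{thm: BL}.

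\begin{step}
The diameter of $N_a$ stays bounded as $a\to1$.
\end{step}

The $d_a$-distance $f$ from a $\gT$-orbit is $\gT$-invariant. Hence $|\nabla f|^2=\Gamma_a(f)\le1$, and so $\diam(N_a/\gT)\le\diam(N,d)$.

Suppose $\diam N_a\to\infty$. We finish as in the proof of the Diameter Ratio Theorem in \cite{KW}. Rescaled to diameter $1$, the spaces $N_a$ subconverge equivariantly to an $\mathrm{RCD}(0,n)$ space of diameter $1$ with a transitive isometric action of a compact abelian group. By Theorem~\ref{thm: rcd} b) the limit is a torus of positive dimension. The fundamental group of a compact length space close to a torus surjects onto that of the torus \cite{SW}. This is impossible, since $N_a$ is homeomorphic to $N$.

\begin{step}
With $d_1=\sup_{a<1}d_a$, the space $N_1=(N,d_1,m)$ is $\mathrm{RCD}(0,n)$, and $\dim N_1\ge\dim N$.
\end{step}

The spaces $N_a$ are uniformly doubling and have bounded diameter, so $d_1$ is totally bounded. It is complete, because $d_1\ge d$ and $d_1$ is lower semicontinuous with respect to $d$. Thus $(N,d_1)$ is compact, and the identity $N_1\to N$ is a homeomorphism. By Dini's theorem $d_a\to d_1$ uniformly. Hence $N_a\to N_1$ in the measured sense, and $N_1$ is $\mathrm{RCD}(0,n)$.

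By Theorem~\ref{thm: rcd} a), $m$ is concentrated on a set whose Hausdorff dimension for $d_1$, and hence for $d$, is at most $\dim N_1$. The same theorem applied to $N$ gives $\dim N\le\dim N_1$.

\begin{step}
The rank of $\Gamma_1$ is at least $\dim N_1$ almost everywhere.
\end{step}

Let $f$ be Lipschitz for $d$. Lemma~\ref{lem: conv} b), applied to $N_a\to N_1$, shows that the gradient of $f$ in $N_1$ satisfies
\begin{equation}\label{eq: gamma1}
|\nabla f|_{N_1}^2\le\Gamma_1(f).
\end{equation}

These functions are dense in $W^{1,2}(N_1)$. Indeed, let $g$ be $1$-Lipschitz for $d_1$. Then $g_a(x)=\min_y\bigl(g(y)+d_a(x,y)\bigr)$ is Lipschitz for $d$ and $1$-Lipschitz for $d_1$, and $g_a\to g$ uniformly. So $g_a\to g$ weakly in $W^{1,2}(N_1)$, and a weakly dense subspace is dense.

Hence there is a countable $\mathbb{Q}$-vector space of $d$-Lipschitz functions whose gradients generate the tangent module of $N_1$. At almost every point, $\dim N_1$ of them have a positive definite Gram matrix in $N_1$. By \eqref{eq: gamma1} their Gram matrix for $\Gamma_1$ is positive definite too.

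\smallskip
By Steps 3 and 4, the form $\Gamma_1$ has rank $\dim N$ almost everywhere, as required.
\end{proof}

We return to the situation fixed in section~\ref{sec: limits}.

\begin{prop}\label{prop: key}
For almost every $y\in Y$ we have $\dim\ker v(y)\le b_1(K)$.
\end{prop}

\begin{proof}
Lift the flows of the $z_j$ to the universal cover $\R^\beta\times N$ of $K$. The lifts commute with each other and with the deck group, and they respect the product. An isometry of $\R^\beta$ which commutes with a crystallographic group is a translation by a vector fixed by all linear parts. So the lift of $z_j$ is $\tau_j+z_j^N$, where the $z_j^N$ generate commuting measure preserving isometric flows on $N$, and the constant vectors $\tau_j$ span a space of dimension at most $b_1(K)$.

Inequality \eqref{eq: bochner} is local. To apply it on the cover, split $\chi$ by a good partition of unity into pieces with evenly covered supports, and multiply $f$ by a good cutoff function equal to $1$ near each support. It therefore holds for $f\in\cA(N)$, regarded as a function on $\R^\beta\times N$, and for $\chi$ the product of a bump function on $\R^\beta$ with a nonnegative element of $\cA(N)$. Integrating over $\R^\beta$ we obtain \eqref{eq: bochner} on $N$ for the fields $z_j^N$. These fields also inherit \eqref{eq: contraction}.

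Consider a point at which the conclusion of Theorem~\ref{thm: stretch} holds for the $z_j^N$. If $t\in\ker v$ and $t\ne0$, then
\[
|t|^2=\Bigl|\sum t_j\tau_j\Bigr|^2+\Bigl|\sum t_jz_j^N\Bigr|^2<\Bigl|\sum t_j\tau_j\Bigr|^2+|t|^2 .
\]
So the map $t\mapsto\sum t_j\tau_j$ is injective on $\ker v$.
\end{proof}

\section{The Induction Theorem for vertical frames}\label{sec: induction}

\begin{thm}[Induction Theorem]\label{thm: induction}
In the situation of Theorem~\ref{thm: cc}, suppose that there is a vertical frame of rank $c$, and let $S_i\subset B_1(p_i)$ be substantial. Then along a subsequence there are $q_i\in S_i$ with a tower over $\R^k$ whose levels satisfy $\sum b_1(K_j)\ge c$.
\end{thm}

\begin{proof}
We use descending induction on $k$. If $k=n$, then $c=0$ and the empty tower will do. Let $k<n$, and take $\lambda_i$ and $G_i$ from Theorem~\ref{thm: kw}.

Let $h_i$ be the sum of the integrands in \eqref{eq: cc} and \eqref{eq: frame}. By the weak type 1-1 inequality there are $\delta_i\to0$ such that
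\[
\sup_{r\le1}\fint_{B_r(x)}h_i\le\delta_i
\]
for all $x$ in a subset of $B_1(p_i)$ whose relative volume tends to $1$. By the Vitali covering lemma, the points $x\in S_i$ with
\[
\vol\bigl(S_i\cap B_{1/\lambda_i}(x)\bigr)<\eta\vol\bigl(B_{1/\lambda_i}(x)\bigr)
\]
have total volume at most $C(n)\eta\vol(B_1(p_i))$. For a small fixed $\eta$ we can therefore choose $x_i\in G_i$ which satisfies the first inequality and violates the second.

Put $M_i'=\lambda_iM_i$. Then $(M_i',x_i)$ converges to $Y=\R^k\times K$, we are in the situation of section~\ref{sec: limits}, and $S_i$ fills a definite portion of the unit ball. Note that $k'=\dim Y=k+\dim K>k$.

By Proposition~\ref{prop: key} we can choose a point $y\in Y$ which is suitable for a slow blow-up, is a Lebesgue point of $v$, and satisfies $\dim\ker v(y)\le b_1(K)$. Let $y_i\to y$ and $\chi=\max\{0,1-\mu\,d(y_i,\cdot)\}$. For $Z=\sum t_jZ_j$ with limit $z$ put
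\[
a_i(\mu)=\sup\Bigl\{\Bigl|\int\chi\,ZF\Bigr|\Big/\!\int\chi\ \Bigm|\ F\colon M_i'\to\R\text{ is $1$-Lipschitz}\Bigr\}.
\]
By the Arzel\`a--Ascoli theorem and the definition of $z$, the upper limit of $a_i(\mu)$ as $i\to\infty$ is at most the $\chi$-weighted average of $|z|$ around $y$. This average tends to $|z|(y)$ as $\mu\to\infty$. We choose a slow blow-up $(\mu_iM_i',y_i)\to(\R^{k'},0)$ with $\limsup a_i(\mu_i)\le|z|(y)$ for all rational $t$.

Let $\bar b$ be the harmonic maps of Theorem~\ref{thm: cc} for this new sequence. We may assume that the first two sums in \eqref{eq: frame} still tend to $0$ on all balls. The gradient of $Z_j\bar b$ then tends to $0$ in $L^2_{\rm loc}$, so $Z_j\bar b$ converges to a constant vector $A_j\in\R^{k'}$.

Take for $F$ a $1$-Lipschitz approximation of a linear function $\ell$ of norm $1$. Since $Z$ is divergence free, replacing $F$ by $\ell\circ\bar b$ does not change the limit of $\int\chi\,ZF$. Hence
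\[
\Bigl|\sum t_jA_j\Bigr|\le\Bigl|\sum t_jz_j\Bigr|(y)\quad\text{for all }t\in\R^c .
\]

Now consider the fields $Z_j-\sum_\alpha A_j^\alpha\nabla\bar b^\alpha$. They are bounded and divergence free. Their covariant derivatives and their inner products with the $\nabla\bar b^\alpha$ tend to $0$. Their Gram matrix tends to
\[
\bigl(\delta_{jl}-\langle A_j,A_l\rangle\bigr)_{j,l}\ge v(y).
\]
Suitable constant linear combinations of them thus form a vertical frame of rank at least $c-b_1(K)$.

We apply the induction hypothesis to $(\mu_iM_i',y_i)$ and to the part of $S_i$ in its unit ball. This gives $q_i\in S_i$ and a tower over $\R^{k'}$ whose levels $K_2,\dots,K_s$ satisfy $\sum_{j\ge2}b_1(K_j)\ge c-b_1(K)$. In $M_i'$ the points $q_i$ converge to $y$. So we can add $K_1=K$ as the first level, at the scale $1/\lambda_i$.
\end{proof}

\section{Circles and tori}\label{sec: main}

\begin{proof}[Proof of Theorem~\ref{thm: circles}]
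A slow blow-up at a suitable point of the limit converges to $\R^k$, has $\Ric\ge-\eps_i\to0$, and has a definite portion of its unit ball in $S_i$. After multiplying the forms by constants it still has $\cF$-structures. Lemma~\ref{lem: frame} provides a vertical frame of rank at least $c(k)$, and Theorem~\ref{thm: induction} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: tori}]
In the preceding proof the vertical frame has rank $n-k$. This follows from Lemma~\ref{lem: algebra} in case a) and from Lemma~\ref{lem: lagr} in case b). Therefore
\[
\sum b_1(K_j)\ge n-k=\sum\dim K_j ,
\]
and \eqref{eq: b1} shows that each $K_j$ is a flat torus.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: llc}]
Suppose that $k$ has one of the excluded values. By Lemma~\ref{lem: algebra} and Theorem~\ref{thm: circles} there are $r_i\to0$ and $q_i$ with $(\frac1{r_i}M_i,q_i)\to\R^l\times K$, where $K$ is compact and $b_1(K)>0$.

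Choose a continuous map $K\to S^1$ and a loop through the base point on which it has nonzero degree. The loop is approximated by loops in $B_{Dr_i}(q_i)$, with $D$ independent of $i$. By a partition of unity, the map is approximated by continuous maps $B_{LDr_i}(q_i)\to S^1$. For large $i$ these have nonzero degree on the approximating loops, contrary to the hypothesis.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: bounded}]
Otherwise the complements of the sets in question are substantial along a subsequence. By Theorem~\ref{thm: tori} they contain points $q_i$ with a tower of flat tori. At the last scale $r_i=r_i^s$ the limit $\R^{k_s}\times K_s$ is a flat $n$-manifold with finite injectivity radius. By \cite{Co,An} the convergence is smooth. So $\inj(q_i)/r_i$ is bounded, and $r_i^2|\Rm|\to0$ on $B_{Dr_i}(q_i)$ for every $D$. This contradicts the choice of $q_i$.
\end{proof}

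\section*{Final Remarks}

Theorem~\ref{thm: tori} describes one scale at a time. When a tower has several levels, the manifolds may still have large curvature and complicated topology on a small subset of each ball of radius $r_i^1$. For this reason we do not obtain a fibration whose fiber has dimension $n-k$, and in case b) we do not obtain special Lagrangian tori.

\begin{problem}
\begin{enumerate}
\item[a)] Suppose the manifolds in Theorem~\ref{thm: tori} are Ricci flat. Do the levels of a generic tower assemble to an embedded nilmanifold of dimension $n-k$?
\item[b)] For Ricci flat manifolds without parallel forms which collapse in codimension at most $3$, the last level of a tower is flat by \cite{ChN}. Are the other levels flat as well?
\end{enumerate}
\end{problem}

\end{document}
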